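\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\fl}{\mathcal T}
\newcommand{\n}{\mathsf n}
\newcommand{\ve}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}

\title{Global well-posedness and superdiffusive mass transport for nonlinear
Schr\"odinger equations with two different thermal states at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent\emph{We consider the defocusing quintic Schr\"odinger equation and the
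nonlocal Gross-Pitaevskii equation on the line. The two half-lines start in
thermal equilibrium, at the same temperature but with different chemical
potentials. We construct a unique global flow for almost all such data and prove
an exact fluctuation relation for the mass that crosses the junction. We then
show that this mass reaches the size $t^\alpha$ by time $t$, for some
$\alpha>1/2$, so that Fick's law fails. No noise, small coupling or
integrability is assumed.}\\

\noindent{\bf Keywords} Nonlinear Schr\"odinger equation; Gibbs measure;
Non-equilibrium dynamics; Anomalous transport.\\

\noindent{\bf Mathematics Subject Classification} 35Q55; 35R60; 82C05; 82C70.
\end{abstract}

\section{Introduction}
\subsection{The problem}
A classical way of driving an infinite Hamiltonian system out of equilibrium is
to prepare its two halves in different Gibbs states and put them in contact. We
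study this experiment for
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\partial_x^2u=V[u]\,u\ \text{ on }\R\times\R,\qquad
V[u]=g|u|^4+W*|u|^2 .
\end{equation}
For $W=0$ this is the quintic Schr\"odinger equation. For $g=0$ it is, up to a
phase, the nonlocal Gross-Pitaevskii equation. The initial datum is distributed
according to the formal measure $e^{-\HH(u)}du$, where
\begin{equation}\label{H}
\HH(u)=\int\Big(|\partial_xu|^2+m(x)|u|^2+\frac g3|u|^6
+\frac12(W*|u|^2)|u|^2\Big)dx .
\end{equation}
The function $m$, which is minus the chemical potential, takes different values
at $-\infty$ and $+\infty$. It does not appear in \eqref{NLS}, so the measure is
not invariant. Two questions arise. Does the dynamics exist? If it does, how much
mass flows from one side to the other? Fick's law predicts an amount of order
$\sqrt t$. Deciding the validity of such laws for deterministic non-integrable
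systems is a long-standing problem (see \cite{BLR}).

The first question has been answered in equilibrium, that is for constant $m$.
The Gibbs measures were introduced by Lebowitz, Rose and Speer \cite{LRS}, and
Bourgain proved their invariance on the circle \cite{B94} and, for the cubic
equation, on the line \cite{B00}. Bringmann and Staffilani \cite{BS} reached the
quintic equation on the line. Deterministic results with non-zero conditions at
infinity, such as \cite{dL,DSS,Klaus}, concern bounded data. Our data are
unbounded and have H\"older regularity below $1/2$.

Regarding the second question, ballistic transport is known for harmonic systems
\cite{SL} and predicted for integrable ones \cite{BCNF,CDY}. The idea that
conservation of momentum enhances transport also in non-integrable systems
appears in \cite{PC}. The closest work to ours is that of Doyon \cite{Doyon}, who
bounds the current in a quantum system from below by the difference of pressures
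divided by a propagation speed, under assumptions on the steady state. For
\eqref{NLS} at positive temperature, both the pressure and the propagation speed
are infinite. We are not aware of any previous lower bound on the transport for
the quintic or the nonlocal equation.

\subsection{Main results}
We assume that $g\ge0$ and that $W$ is an even Lipschitz function with
\begin{equation}\label{W}\tag{$\mathcal W$}
W\ge0,\qquad \widehat W\ge0,\qquad |W(x)|+|W'(x)|\le C\langle x\rangle^{-3}.
\end{equation}
The function $m$ is smooth and nondecreasing, with $m(x)=m_\pm$ for $\pm x\ge1$
and $0<m_-<m_+$. We fix a smooth even function $\zeta$ supported in $(-1,1)$,
with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$.

For $L\ge4$, let $\T_L=\R/2L\mathbb Z$ and $m_L=m_-+(m-m_-)\zeta(\cdot/L)$. We
denote by $\nu_L$ the probability measure on $C(\T_L)$ given by \eqref{H} with
$m_L$ in place of $m$. It is defined by its density with respect to the complex
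Gaussian field of covariance $(-\partial_x^2+m_-)^{-1}$. We regard functions on
$\T_L$ as periodic functions on $\R$. By Lemma~\ref{moments} the family $(\nu_L)$
is tight in $C(\R)$, and \emph{$\nu$ denotes any of its limit points as
$L\to\infty$}.

We set
$$N(u)=\sup_{x\in\R}\frac{\|u\|_{C^{2/5}([x,x+1])}^2
+g\|u\|^4_{L^\infty([x,x+1])}}{\log(2+|x|)} .$$
A distributional solution $u\in C(\R^2)$ of \eqref{NLS} is called
\emph{admissible} if $t\mapsto N(u(t))$ belongs to $L^q_{\rm loc}(\R)$ for every
$q<\infty$.

\begin{teo}\label{global}
There is a Borel set $\Sigma\subset C(\R)$ with $\nu(\Sigma)=1$ such that every
$u_0\in\Sigma$ is the initial value of exactly one admissible solution $u$ of
\eqref{NLS}. The maps $\fl_t:u_0\mapsto u(t)$ form a measurable group of
transformations of $\Sigma$.
\end{teo}

The mass on each half-line is infinite. We measure its variation with smooth
cut-offs, as in the generalized mass of B\'ethuel et al.\ \cite{BGSS} and de
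Laire \cite{dL}:
\begin{equation}\label{Q}
Q_t^R=\int_\R(m(x)-m_-)\,\zeta(x/R)\big(|u(t,x)|^2-|u_0(x)|^2\big)dx,\qquad
Q_t=\lim_{j\to\infty}Q_t^{2^j}.
\end{equation}
Thus $Q_t/(m_+-m_-)$ is the mass that has crossed the junction from left to
right.

\begin{teo}\label{fluct}
The limit in \eqref{Q} exists $\nu$-almost surely, locally uniformly in $t$.
Moreover, for every $t\in\R$:
\begin{itemize}
\item[$(i)$] $\fl_t$ maps the measure $e^{-Q_t}\nu$ to $\nu$. In particular $\nu$
is quasi-invariant, and $\int Q_t\,d\nu$ is the relative entropy of the law of
$u(t)$ with respect to $\nu$.
\item[$(ii)$] $\int F(-Q_t)e^{-Q_t}d\nu=\int F(Q_t)\,d\nu$ for every bounded
Borel function $F$.
\item[$(iii)$] $\int e^{\gamma|Q_t|}d\nu\le e^{C(1+|t|)}$, with $\gamma,C>0$
independent of $t$.
\end{itemize}
\end{teo}

Our main result is the lower bound.

\begin{teo}\label{transport}
Assume that $W=0$ or $g=0$. There exist $\alpha>\frac12$ and $c>0$ such that, for
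all large $t$,
$$\nu\Big(\max_{0\le s\le t}Q_s<ct^\alpha\Big)\le e^{-ct^\alpha}.$$
Consequently $\liminf_{t\to\infty}t^{-\alpha}\max_{0\le s\le t}Q_s>0$ almost
surely. If $g=0$, one can take $\alpha=\frac23$.
\end{teo}

Some comments on these statements are in order.
\begin{itemize}
\item There is no smallness condition on $g$, $W$ or $m_+-m_-$. The temperature
has been set to one by rescaling $u$.
\item Theorem~\ref{fluct}-(ii) is a relation of the type discovered by Evans and
Searles \cite{ES} and by Jarzynski and W\'ojcik \cite{JW} for finite systems.
Here it holds in infinite volume.
\item The two bounds do not match. Theorem~\ref{fluct}-(iii) says that the
transport is at most ballistic. We expect $\alpha=1$ but do not prove it, and our
lower bound concerns the running maximum of $Q$.
\item The case of two different temperatures is not treated. The conditions
$m_->0$ and \eqref{W} serve to make $\HH$ uniformly convex.
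\end{itemize}

The proof of Theorem~\ref{transport} runs as follows. As long as $Q_t\le h$,
convexity forces the solution to have the form $u(t)=\phi+w$, where $\phi$ is a
typical sample of $\nu$ and $w$ has energy of order $h$. On such functions, a
suitably truncated momentum increases at a rate bounded from below. After a time
$t$ it is too large to be carried by $w$, unless $h\ge ct^\alpha$. The use of
entropy to control currents is in the spirit of Yau's method \cite{Yau}. The
difficulty is the force exerted by the frequencies removed in the truncation. For
the quintic equation, a direct estimate of this force would only give
$\alpha=\frac12$. We go further by means of a normal form, in the sense of Shatah
\cite{Shatah}.

\subsection{Examples}
\begin{enumerate}
\item[(i)] For $W=0$ and $g=1$, Theorem~\ref{global} is a non-equilibrium
counterpart of the quintic result of \cite{BS}, and Theorem~\ref{transport} shows
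that the transport is superdiffusive.
\item[(ii)] The kernels $e^{-|x|}$, $e^{-x^2}$ and $(1-|x|)_+$ satisfy \eqref{W}.
For the corresponding Gross-Pitaevskii equations, the transferred mass reaches
the size $t^{2/3}$.
\end{enumerate}

Section~\ref{s-gibbs} collects the properties of $\nu_L$, and
Section~\ref{s-balance} the local balance of mass and momentum. The dynamics on
the torus is studied in Section~\ref{s-torus}. Theorems~\ref{global} and
\ref{fluct} are proved in Section~\ref{s-global}, and Theorem~\ref{transport} in
Section~\ref{s-transport}.

\section{Local Gibbs measures}\label{s-gibbs}
We identify $\C$ with $\R^2$, and write $\rho=|u|^2$ and
$\delta_yf(x)=f(x+\frac y2)-f(x-\frac y2)$. The integral with respect to $\nu_L$
is denoted by $\nu_L(\cdot)$, and the norm of $L^q(\nu_L)$ by $\|\cdot\|_q$.
Constants do not depend on $L$. We set
$$\E(w)=\|w\|^2_{H^1(\T_L)}+g\|w\|^6_{L^6(\T_L)} .$$
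The first three lemmas hold, with the same constants, when $m_L$ is replaced by
any bounded function $\ge m_-/2$. The first one is a form of Maurey's inequality
\cite{Maurey} (see also \cite{BL}).

\begin{lema}\label{maurey}
There is $c_1>0$ such that, for every compact set $\G\subset C(\T_L)$ and $h>0$,
$$\nu_L\big(u\notin\G+\{\E\le h\}\big)\le e^{-c_1h}/\nu_L(\G).$$
\end{lema}
\begin{proof}
The second derivative of $\frac12\int(W*\rho)\rho$ in a direction $w$ is
$$4\int\big(W*\Re(\bar uw)\big)\Re(\bar uw)+2\int(W*\rho)|w|^2 ,$$
which is nonnegative by \eqref{W}. Since $|z|^2$ and $|z|^6$ are uniformly
convex,
$$\tfrac12\HH(u)+\tfrac12\HH(\phi)-\HH\big(\tfrac{u+\phi}2\big)
\ge\tfrac{c_1}2\,\E(u-\phi).$$
Let $\nu_{L,J}$ be the probability measure proportional to $e^{-\HH}$ on the
trigonometric polynomials of degree $J$. By the Pr\'ekopa-Leindler inequality,
$\nu_{L,J}(X)\,\nu_{L,J}(Y)\le e^{-c_1h}$ whenever $\E(u-\phi)\ge h$ on
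$X\times Y$. We take for $X$ a neighborhood of $\G$, and for $Y$ the complement
of the closed set $\overline X+\{\E\le h\}$. As $J\to\infty$, $\nu_{L,J}$
converges weakly to $\nu_L$. We conclude by shrinking $X$ to $\G$, using that
$\{\E\le h\}$ is compact in $C(\T_L)$.
\end{proof}

We say that a real functional $f$ has \emph{modulus} $\omega$ if there is a set
$\G$ with $\nu_L(\G)\ge\frac34$ such that
$$|f(\phi+w)-f(\phi)|\le\omega(h)\qquad
\text{for all }\phi\in\G,\ h\ge1,\ \E(w)\le h .$$
Here $\omega$ is always nondecreasing, with $\omega(h)\le h^5\omega(1)$. Below,
the sets $\G$ are obtained from Markov's inequality. We enlarge the constants
without further mention, so that their intersections have measure at least
$\frac34$.

\begin{lema}\label{conc}
If $f$ has modulus $\omega$, then $\|f-\nu_L(f)\|_q\le C_q\,\omega(1)$ and
$$\nu_L\big(|f-\nu_L(f)|>C\omega(h)\big)\le8e^{-c_1h},\qquad h\ge1.$$
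\end{lema}
\begin{proof}
Let $\mu$ be a median of $f$. The sets $\G\cap\{f\le\mu\}$ and
$\G\cap\{f\ge\mu\}$ have measure at least $\frac14$. Lemma~\ref{maurey}, applied
to their compact subsets, gives $\nu_L(|f-\mu|>\omega(h))\le8e^{-c_1h}$.
Integrating in $h$, we get $\|f-\mu\|_q\le C_q\omega(1)$, and in particular
$|\nu_L(f)-\mu|\le C\omega(1)$.
\end{proof}

For $K\ge1$ we introduce the rescaled increments
$$\beta^u_x(y)=K^{1/2}\big(u(x+y/K)-u(x)\big).$$

\begin{lema}\label{moments}
Let $q<\infty$, $a<\frac12$ and $1\le S\le K$.
\begin{itemize}
\item[$(i)$] $\|u(x)\|_q\le C_q$ and $\|u(x)-u(y)\|_q\le C_q|x-y|^{1/2}$.
Moreover, $\|u\|_{C^a([x,x+1])}$ and $S^{-1/2}\sup_{|y|\le S}|\beta^u_x(y)|$ are
bounded in $L^q(\nu_L)$.
\item[$(ii)$] $\|N(u)\|_q\le C_q$.
\item[$(iii)$] If $\theta$ is bounded and $m_L-\theta\ge m_-/2$, then
$\nu_L(e^{\int\theta\rho})\le e^{C\|\theta\|_{L^1}}$.
\end{itemize}
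\end{lema}
\begin{proof}
The components of $u(x)$ and $u(x)-u(y)$ have mean zero, and moduli $C\sqrt h$
and $C\sqrt{|x-y|h}$. Hence (i) follows from Lemma~\ref{conc} and Kolmogorov's
criterion.

We have $\|w\|^2_{C^{2/5}}+g\|w\|_{L^\infty}^4\le C\E(w)$. By (i) and
Lemma~\ref{maurey}, the numerator in the definition of $N$ has exponential tails
on each interval of length two. A union bound gives (ii).

By Jensen's inequality, $\log\nu_L(e^{\int\theta\rho})$ is at most the mean of
$\int\theta\rho$ under the measure associated with $m_L-\theta$. Applying (i) to
that measure, we obtain (iii).
\end{proof}

Let $\mathsf b$ be the two-sided complex Brownian motion with
$\EE|\mathsf b(y)|^2=|y|$. Wick products of components of $\beta^u_x$ are always
formed with the covariance of $\mathsf b$. The next lemma says that $\beta_x^u$
is close to $\mathsf b$.

\begin{lema}\label{wick}
Let $1\le S\le K$ and $n\ge1$. Let $\eta_j$ be a real component of
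$\beta_x^u(y_j)$, with $|y_j|\le S$, and let $P$ be a monomial in the components
of $u(x)$. Then
$$|\nu_L(P\,\wick{\eta_1\cdots\eta_n})|\le CS^CK^{-\min(n,2)/2}.$$
In particular, for $|y|\le1$,
\begin{equation}\label{var}
\nu_L(|\delta_yu(x)|^2)=|y|+O(|y|^{3/2}).
\end{equation}
\end{lema}
\begin{proof}
Call a functional \emph{regular} if it is a finite sum of integrals of products
of point values of $u$, against measures of total variation at most $CS^C$. We
prove the estimate for all regular $P$.

Let $f$ be the signed indicator of the segment from $x$ to $x+y_1/K$, and let
$\vartheta$ be a fixed bump function of integral one centered at $x$. Let $\psi$
be the compactly supported primitive of $\frac12K^{1/2}(f-\vartheta\int f)$,
multiplied by the unit vector of $\R^2$ that corresponds to $\eta_1$. Then
$\|\psi\|_{L^\infty}\le CSK^{-1/2}$, and the derivatives in the direction $\psi$
satisfy
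$$D_\psi\HH=\eta_1+K^{-1/2}r,\qquad D_\psi P=K^{-1/2}r',\qquad
D_\psi\eta_j=c_{1j}+O(S^2K^{-1}).$$
Here $r$ and $r'$ are regular, and $c_{1j}$ is the Brownian covariance. The
Cameron-Martin formula gives $\nu_L(D_\psi F)=\nu_L(F\,D_\psi\HH)$. Taking
$F=P\,\wick{\eta_2\cdots\eta_n}$, we obtain
$$\nu_L(P\,\wick{\eta_1\cdots\eta_n})
=K^{-1/2}\nu_L\big((r'-rP)\,\wick{\eta_2\cdots\eta_n}\big)+O(S^CK^{-1}).$$
This proves the case $n=1$, and a second application proves the case $n\ge2$. For
\eqref{var} we take $K=1/|y|$.
\end{proof}

\section{Balance of mass and momentum}\label{s-balance}
Let $\kappa\in C_0^\infty(-1,1)$ be even, nonincreasing on $[0,1]$ and of
integral one. We set $\kappa_K(y)=K\kappa(Ky)$ and $k=-\kappa_K'$, so that $k$ is
odd and $yk(y)\,dy$ is a probability measure. With
$\n(x,y)=\bar u(x-\frac y2)u(x+\frac y2)$ and $\chi$ a smooth real function on
$\T_L$, we define
\begin{align*}
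A_\chi(u)&=\iint\chi(x)k(y)\Im\n\,dx\,dy,\\
B_\chi(u)&=\iint\big(2\chi'(x)k'(y)-\chi(x)k(y)\,\delta_yV(x)\big)\Re\n\,dx\,dy .
\end{align*}
The functional $A_\chi$ is the momentum $\int\chi\Im(\bar u\,\partial_xu)$,
truncated at frequency $K$.

\begin{lema}\label{balance}
Let $u$ be a continuous solution of $i\partial_tu+\partial_x^2u=Vu$ on
$\R\times\T_L$, with $V$ real and continuous. Then
$\frac d{dt}A_\chi(u)=B_\chi(u)$, and for smooth $\theta$,
\begin{equation}\label{mass}
\int\theta\big(\rho(t)-\rho(0)\big)dx
=\lim_{K\to\infty}2\int_0^tA_{\theta'}(u(s))\,ds .
\end{equation}
\end{lema}
\begin{proof}
Mollifying in space and passing to the limit, we have
$\partial_t\n=2i\partial_x\partial_y\n-i\,\delta_yV\,\n$ in the sense of
distributions. We test the imaginary part against $\chi k$ and the real part
against $\theta\kappa_K$. In the second identity, the term containing $\delta_yV$
tends to zero as $K\to\infty$, by continuity.
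\end{proof}

\begin{lema}\label{Abound}
Uniformly in $K$, the functional $A_\chi$ has mean zero and modulus
$C\|\chi\|_{H^1}\sqrt h+C\|\chi\|_{W^{1,\infty}}h$. If $\|\chi\|_{W^{1,\infty}}$
is smaller than a fixed constant, then
$\nu_L(e^{|A_\chi|})\le C\exp(C\|\chi\|_{H^1}^2)$.
\end{lema}
\begin{proof}
The mean vanishes because $\nu_L$ is invariant under complex conjugation. After
an integration by parts in $y$, the part of $A_\chi(\phi+w)$ that is linear in
$w$ equals
$$2\Im\iint\bar\phi(x)\,\kappa_K(y)\,
\partial_y\big[\chi(x+\tfrac y2)w(x+y)\big]dx\,dy .$$
It is bounded by $X(\phi)\|w\|_{H^1}$, with $\|X\|_2\le C\|\chi\|_{H^1}$. In the
same way, $|A_\chi(w)|\le C\|\chi\|_{W^{1,\infty}}\|w\|_{H^1}^2$. This gives the
modulus, and the exponential bound follows from Lemma~\ref{conc}.
\end{proof}

\section{Dynamics on the torus}\label{s-torus}
We begin with the standard compactness construction of stationary solutions (see
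e.g.\ \cite{BTT}). Uniqueness is not needed at this stage.

\begin{lema}\label{stat}
There is a stationary random continuous solution of
$i\partial_tu+\partial_x^2u=(V[u]+m_L)u$ on $\T_L$ whose law at each time is
$\nu_L$. There is also a stationary random continuous solution of \eqref{NLS} on
$\T_L$ whose law at each time is the measure $\mu_L$ associated with the constant
$m_-$.
\end{lema}
\begin{proof}
The Galerkin truncation of the first equation is the Hamiltonian system of $\HH$,
so it preserves $\nu_{L,J}$. The truncation of \eqref{NLS} conserves mass and
energy, so it preserves the analogous approximation of $\mu_L$. In both cases,
for fixed $L$ and uniformly in $J$, the spatial increments satisfy the bounds of
Lemma~\ref{moments}-(i). Comparing $u$ with $\kappa_K*u$ and using the equation,
we see that the $L^q$ norm of $u(t,x)-u(s,x)$ is at most
$C(K^{-1/2}+K^2|t-s|)$. The choice $K=|t-s|^{-2/5}$ and Kolmogorov's criterion
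give tightness in $C(\R\times\T_L)$. Any limit point has the required properties.
\end{proof}

Let $M(u)=\int(m_L-m_-)\rho$, so that $\nu_L$ is proportional to $e^{-M}\mu_L$.
We denote by $\PP_L$ the law of the second solution of Lemma~\ref{stat},
multiplied by $e^{-M(u(0))}$ and normalized. Under $\PP_L$, the function $u$
solves \eqref{NLS} and $u(0)$ has law $\nu_L$. Moreover
$Q^L_t=M(u(t))-M(u(0))$. By stationarity, for every nonnegative functional $F$ of
the path,
\begin{equation}\label{key}
\EE_L\big[e^{-Q_t^L}F(u(t+\cdot))\big]=\EE_L[F(u)] .
\end{equation}
By H\"older's inequality it follows that, for $f\ge0$ and $\gamma>0$,
\begin{equation}\label{transfer}
\EE_Lf(u(t))\le\big(\EE_Le^{\gamma Q_t^L}\big)^{\frac1{1+\gamma}}\,
\nu_L\big(f^{1+1/\gamma}\big)^{\frac\gamma{1+\gamma}} .
\end{equation}
We close this inequality by an absorption argument that goes back to Cruzeiro
\cite{Cruzeiro}. To reach long times, we first smooth $m$ at a scale proportional
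to $t$.

\begin{prop}\label{upper}
There exist $\gamma\in(0,1)$ and $C>0$ such that, for $T\ge1$ and $L\ge CT$,
$$Z:=\sup_{|t|\le T}\EE_Le^{\gamma Q^L_t}\le e^{CT}.$$
\end{prop}
\begin{proof}
Let $b>0$ be small and $\gamma=b^2$. The total mass is conserved by \eqref{mass},
so $Q_t^L\le m_+\|u(0)\|_{L^2}^2$. Hence $Z<\infty$ by Lemma~\ref{moments}-(iii).

Let $R=\Lambda T\le L/4$, with $\Lambda$ large. We set
$$\tilde m=m_-+(m(\cdot/R)-m_-)\zeta(\cdot/L),\qquad
D(u)=\int(m_L-\tilde m)\rho .$$
The function $m_L-\tilde m$ is supported in $[-R,R]$, and
$\|\tilde m'\|_{W^{1,\infty}}+\|\tilde m'\|_{H^1}^2\le C/R$. By \eqref{mass},
$$Q_t^L=D(u(t))-D(u(0))+\lim_{K\to\infty}2\int_0^tA_{\tilde m'}(u(s))\,ds .$$
We apply H\"older's inequality with exponents $\frac1{1-2b},\frac1b,\frac1b$. In
the third factor we use Fatou's lemma and Jensen's inequality in $s$. Then
\eqref{transfer}, applied to the first and third factors, yields
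$$Z\le Z^{\frac{1-b}{1+\gamma}}\;
\nu_L(e^{pD})^{\frac{\gamma(1-2b)}{1+\gamma}}\;\nu_L(e^{-bD})^b\;
\sup_K\nu_L\big(e^{C_bT|A_{\tilde m'}|}\big)^{\frac{\gamma b}{1+\gamma}},
\qquad p=\frac{1+\gamma}{1-2b}.$$
For small $b$, both $m_L-p(m_L-\tilde m)$ and $m_L+b(m_L-\tilde m)$ are at least
$m_-/2$. By Lemma~\ref{moments}-(iii), the two factors containing $D$ are at most
$e^{CR}$. If $\Lambda$ is large, so is the last factor, by Lemma~\ref{Abound}.
Since $Z$ is finite, the conclusion follows.
\end{proof}

\section{Global existence and uniqueness}\label{s-global}
The proof of uniqueness follows the strategy of \cite{B00,BS}: a weighted $L^2$
estimate for the low frequencies of the difference.

\begin{prop}\label{unique}
Two admissible solutions with the same initial value coincide.
\end{prop}
\begin{proof}
Let $w=u-\tilde u$, $n(t)=1+N(u(t))+N(\tilde u(t))$ and $\lambda(x)=\log(2+|x|)$.
We write
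$$V[u]u-V[\tilde u]\tilde u=aw+b\bar w+\tilde u\;W*\Re(\bar cw),\qquad
c=u+\tilde u .$$
Then $|a|+|b|+|c|^2+|\tilde u|^2\le Cn\lambda$, and the local $C^{2/5}$ norms of
$a,b,c,w$ are at most $C(n\lambda)^2$.

For large $R$, let $P$ be the Fourier multiplier $\zeta(\xi/R)$. We set
$$\sigma=\langle x/R\rangle^{-3/2},\qquad \|f\|_\sigma=\|\sigma f\|_{L^2},\qquad
Y(t)=\|Pw(t)\|_\sigma .$$
For each $j$, convolution with $W$ or with the kernel of $P$ is bounded for the
norm $\|\lambda^j\cdot\|_\sigma$, uniformly in $R$. Splitting at $|x|=R^3$, we
find
$$\|\lambda^jPw\|_\sigma\le C(\log R)^jY+Cn^2R^{-1}.$$
We also have $\|\lambda^j\|_\sigma\le CR^{1/2}(\log R)^j$ and
$|w-Pw|\le C(n\lambda)^2R^{-2/5}$. The H\"older regularity of $a$ gives
$$\|P(aw)-aPw\|_\sigma\le Cn^2R^{-2/5}\|\lambda^2w\|_\sigma
\le Cn^4R^{-1/4}(Y+1),$$
and the same holds for $b\bar w$. In the nonlocal term, $w-Pw$ is only paired
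with the frequencies $|\xi|\ge R/2$ of the H\"older function $W(x-\cdot)\bar c$.
Therefore $|W*(\bar c(w-Pw))|\le C(n\lambda)^4R^{-4/5}$.

Finally $|\sigma'|\le C\sigma/R$, and $\|\partial_xPw\|_\sigma\le CRY$ by
Bernstein's inequality. Differentiating $Y^2$ and collecting these bounds,
$$|Y'|\le C\big(n\log R+n^5R^{-1/4}\big)Y+Cn^5R^{-1/4},\qquad Y(0)=0 .$$
On an interval around $0$ on which $C\int n\,dt\le\frac18$, Gronwall's lemma
gives $Y=O(R^{-1/8})$. Letting $R\to\infty$, we get $w=0$ on this interval. Since
$n$ is locally integrable, the argument can be iterated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
By \eqref{transfer} and Proposition~\ref{upper}, the moment bounds of
Lemma~\ref{moments} hold for $u(t)$ under $\PP_L$, uniformly for large $L$ and
bounded $t$. The time increments are estimated as in Lemma~\ref{stat}, now
uniformly in $L$. Hence $(\PP_L)$ is tight in $C(\R^2)$.

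Let $\PP$ be a limit point along the sequence that defines $\nu$. Under $\PP$,
the function $u(0)$ has law $\nu$ and $u$ solves \eqref{NLS}. Here the tail of
$W*\rho$ is controlled by the uniform moments. Since $N$ is lower semicontinuous,
$\EE N(u(t))^q$ is locally bounded in $t$. Thus $u$ is almost surely admissible.

The admissible solutions form a Borel subset of $C(\R^2)$ that is invariant under
time translations. On this set $u\mapsto u(0)$ is injective, by
Proposition~\ref{unique}. By the Lusin-Souslin theorem its image $\Sigma$ is
Borel, and so is its inverse. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fluct}]
Let $4\le R\le R'\le L$ and $\theta=(m-m_-)(\zeta(\cdot/R')-\zeta(\cdot/R))$.
Then $\|\theta'\|_{H^1}\le CR^{-1/2}$. From \eqref{mass}, \eqref{transfer} and
Lemma~\ref{Abound} we obtain
$$\EE_L\sup_{|t|\le T}|Q^{R'}_t-Q^R_t|\le C_TR^{-1/2}.$$
For fixed $R$, $Q^R$ is a continuous functional of the path. Therefore the limit
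\eqref{Q} exists almost surely, locally uniformly in $t$. Taking $R'=L$, we also
see that
\begin{equation}\label{conv}
(u,Q^L)\text{ under }\PP_L\ \text{ converges in law to }\ (u,Q)\text{ under }\PP .
\end{equation}
By \eqref{key}, $\EE_Le^{-(1+\gamma)Q^L_t}=\EE_Le^{\gamma Q^L_{-t}}$, which is
bounded. Hence $e^{-Q_t^L}$ is uniformly integrable and \eqref{key} passes to the
limit. This gives (i).

Statement (iii) follows from Proposition~\ref{upper} and
$\int e^{-Q_t}d\nu=1$.

For (ii), we note that $Q_{-t}\circ\fl_t=-Q_t$. By (i), the left-hand side equals
$\int F(Q_{-t})\,d\nu$. It remains to observe that $Q_{-t}(\bar u_0)=Q_t(u_0)$
and that $\nu$ is invariant under conjugation.
\end{proof}

\section{Growth of the transferred mass}\label{s-transport}
In this section $\chi=\zeta(\cdot/\ell)$, with $\ell\ge4$ and $L\ge4\ell$. We
write $A=A_\chi$ and $B=B_\chi$. The parameters $\ell$ and $K$ will be chosen in
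terms of $t$.

\subsection{The driving force}
\begin{lema}\label{force}
There is $c_0>0$ such that $\nu_L(B)\ge3c_0$ for all large $K$.
\end{lema}
\begin{proof}
We apply Lemma~\ref{balance} to the first solution of Lemma~\ref{stat}. The mean
of $A$ is constant along this solution, so that
$$\nu_L(B)=\iint k(y)\,\delta_ym(x)\,\nu_L(\Re\n)\,dx\,dy
=\int m'(x)\,\nu_L(\rho(x))\,dx+O(K^{-1/2}).$$
By \eqref{var}, we have
$\nu_L\big(\rho(x-\frac y2)+\rho(x+\frac y2)\big)\ge y/4$ for every $x$, if $y>0$
is small and fixed. Since $m'\ge0$, and $m'$ is bounded below on some interval,
the last integral is bounded below.
\end{proof}

\begin{prop}\label{criterion}
There is $\tau_0>0$ with the following property. Let $t>0$ and $h\ge1$. Let
$\tilde A$ and $\tilde B$ be functionals such that
$\frac d{dt}\tilde A(u)=\tilde B(u)$ along \eqref{NLS}, $\nu_L(\tilde A)=0$ and
$\nu_L(\tilde B)\ge2c_0$. Assume that they have moduli with
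$\omega_{\tilde A}(h)\le\tau_0t$ and $\omega_{\tilde B}(h)\le\tau_0$. Then
$$\PP_L\Big(\max_{0\le s\le t}Q^L_s\le c_1h/4\Big)\le Ce^{-c_1h/4}.$$
\end{prop}
\begin{proof}
Let $\Omega$ be the event in question. By \eqref{key}, for $f\ge0$ and
$0\le s\le t$,
\begin{equation}\label{cheap}
\EE_L\big[\mathbf 1_\Omega f(u(s))\big]\le e^{c_1h/4}\nu_L(f).
\end{equation}
If $\tau_0$ is small, Lemma~\ref{conc} and the Cauchy-Schwarz inequality give
$$\nu_L(|\tilde A|>c_0t/4)\le8e^{-c_1h},\qquad
\nu_L\big((c_0-\tilde B)_+\big)\le Ce^{-c_1h/2}.$$
On the other hand,
$$\tilde A(u(t))-\tilde A(u(0))\ge c_0t-\int_0^t(c_0-\tilde B(u(s)))_+\,ds .$$
Hence either $|\tilde A|>c_0t/4$ at one of the times $0$ and $t$, or the last
integral is at least $c_0t/2$. By \eqref{cheap}, each of these events meets
$\Omega$ in a set of probability at most $Ce^{-c_1h/4}$.
\end{proof}

By Lemma~\ref{Abound}, $A$ has modulus $C(\sqrt{\ell h}+h)$. To study $B$, we set
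$\rho_\pm=\rho(x\pm\frac y2)$ and use
$\Re\n=\frac12(\rho_++\rho_-)-\frac12|\delta_yu|^2$. This gives $B=B_1+B_2+B_3$,
with
\begin{align*}
B_1&=\iint\chi'k'\big(\rho_++\rho_--|\delta_yu|^2\big),\\
B_2&=-\frac12\iint\chi k\,\delta_yV\,(\rho_++\rho_-),\qquad
B_3=\frac12\iint\chi k\,\delta_yV\,|\delta_yu|^2 .
\end{align*}
Since $k'$ is even with integral zero, the part of $B_1$ containing $\rho_\pm$
equals $\int\tilde\chi\rho$, with $|\tilde\chi|\le C\ell^{-3}$. For $|y|\le1/K$
we have $\|\delta_yw\|_{L^2}\le\sqrt h/K$ and
$\nu_L(|\delta_y\phi|^2)\le C/K$. Moreover $\|k'\|_{L^1}\le CK^2$. Hence
\begin{equation}\label{B1}
B_1\ \text{ has modulus }\ C\big(\sqrt{Kh/\ell}+h/\ell\big).
\end{equation}

\subsection{The nonlocal equation}
\begin{proof}[Proof of Theorem~\ref{transport} when $g=0$]
We take $K=t^{2/3}$ and $\ell=K^2$. We claim that $B$ has modulus
\begin{equation}\label{modH}
C\big(\sqrt{h/K}+(h/K)^2\big).
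\end{equation}
For $B_1$ this follows from \eqref{B1}.

The term $B_2$ is a quadratic form in $\rho$. After the change of variable
$x\to x\mp\frac y2$, we replace $\chi(x\mp\frac y2)$ by $\chi(x)$. This changes
the kernel by $O(\ell^{-1}\langle x-z\rangle^{-3})$. The new kernel is
$\chi(x)W_k(x-z)$, where
$$W_k(s)=-\frac12\int k(y)\big(W(s+y)-W(s-y)\big)dy$$
is odd and $O(\langle s\rangle^{-3})$. Symmetrizing, we conclude that $B_2$ has a
kernel that is $O(\ell^{-1}\langle x-z\rangle^{-2})$ and vanishes unless
$|x|\le2\ell$ or $|z|\le2\ell$. H\"older's inequality in $L^4$, for fixed $x-z$,
gives the modulus $C\ell^{-1}\big((\ell^{1/4}+\sqrt h)^4-\ell\big)$. This is
bounded by \eqref{modH}.

In $B_3$ we write $|\delta_yu|^2=|y|+e_y(u)$. The contribution of $|y|$ is
$-\frac12\iint|y|k\,\delta_y\chi\,V$, which has modulus
$C\ell^{-1}(\sqrt{\ell h}+h)$. Next, $\delta_yV=y\,W_y*\rho$, with
$|W_y|\le C\tilde W$ and $\tilde W=\langle\cdot\rangle^{-3}$. The rest of $B_3$
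is therefore an average over $|y|\le1/K$ of
$$f_y(u)=\frac12\int\chi\,(W_y*\rho)\,e_y(u).$$
Let $|\psi|\le1$ be supported in a unit interval. The functional $\int\psi e_y$
has mean $O(K^{-3/2})$ by \eqref{var}, and modulus $CK^{-3/2}h$. By
Lemma~\ref{conc},
\begin{equation}\label{ey}
\Big\|\int\psi\,e_y\Big\|_q\le C_qK^{-3/2}.
\end{equation}
We set $Z_y=W_y(-\cdot)*(\chi e_y(\phi))$ and $a=\tilde W*|\phi|^2$. By
\eqref{ey} with $q=4$, Lemma~\ref{moments} and $\ell=K^2$, the following
quantities have bounded expectation:
\begin{gather*}
K^{1/2}\|\phi Z_y\|_{L^2},\qquad K\|Z_y\|_{L^4},\qquad
K^{-1/2}\|\chi a\,\delta_y\phi\|_{L^2},\\
K^{-1}\|\chi a\|_{L^\infty},\qquad
K\|\tilde W*(\chi|\delta_y\phi|^2)\|_{L^\infty}.
\end{gather*}
We take for $\G$ a set on which their averages in $y$ are bounded. Now
\begin{multline*}
|f_y(\phi+w)-f_y(\phi)|\le\int(2|\phi||w|+|w|^2)|Z_y|\\
+C\int\chi\,(a+\tilde W*|w|^2)
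\big(|\delta_y\phi||\delta_yw|+|\delta_yw|^2\big).
\end{multline*}
After averaging in $y$, the first integral is at most $C(\sqrt{h/K}+h/K)$, and so
are the terms containing $a$. We also have
$\int(\tilde W*|w|^2)|\delta_yw|^2\le Ch^2/K^2$ and
$\int\chi(\tilde W*|w|^2)|\delta_y\phi|^2
\le h\,\|\tilde W*(\chi|\delta_y\phi|^2)\|_{L^\infty}$.
By the Cauchy-Schwarz inequality, the remaining term is at most $C(h/K)^{3/2}$.
This proves \eqref{modH}.

We choose $h=\tau^2K$, with $\tau$ small and fixed. Then $\omega_B(h)\le C\tau$
and $\omega_A(h)\le C\tau t$. Proposition~\ref{criterion} applies to $A$ and $B$,
and \eqref{conv} gives the estimate with $\alpha=\frac23$. The almost sure
statement follows from the Borel-Cantelli lemma.
\end{proof}

\subsection{The quintic equation}
From now on $W=0$ and $g>0$. Given a small $\ve>0$, we take
\begin{equation}\label{param}
K=\ve t,\qquad \ell=K^{3/2}/\ve .
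\end{equation}
We write $X\lesssim Y$ for $X\le C\ve^{-C}Y$. We assume that $K\ge\ve^{-C_0}$,
with $C_0$ as large as needed.

A \emph{density} $\Phi(z,\beta)$ is a finite sum of terms
$$P(z)\int\beta^{a_1}(y_1)\cdots\beta^{a_n}(y_n)\,d\mu(y).$$
Here $P$ is a monomial, the $a_j$ label real components, and $\mu$ is a measure
whose total variation and radius of support are $\lesssim1$. We set
$\Phi[u](x)=\Phi(u(x),\beta^u_x)$.

For signs $\sigma\in\{+,-\}^3$, with $\beta^+=\beta$ and $\beta^-=\bar\beta$, we
set
\begin{gather*}
T^\sigma_\Psi(\beta)=\int\Psi(y)\,
d\beta^{\sigma_1}(y_1)\,d\beta^{\sigma_2}(y_2)\,d\beta^{\sigma_3}(y_3),\\
\Psi^\flat(y_2,y_3)=\int\Psi(s,s+y_2,s+y_3)\,ds .
\end{gather*}
Our kernels $\Psi$ are sums of smooth functions and of averages of indicators of
boxes, so that $T_\Psi^\sigma$ is a density. The norm $\|\Psi^\flat\|_{L^2}$ does
not change if the three variables of $\Psi$ are permuted.

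The next lemma quantifies the cancellations in a centered density.

\begin{lema}\label{cancel}
Let $\psi$ be supported in an interval $I$ of length two, with
$\|\psi\|_{C^{2/5}}\le1$. Let $\Phi$ be a density of total degree at most six,
and set $F(u)=\int\psi\,\Phi[u]$ and
$$X=|F|+\|\psi\,\Phi[u]\|_{H^{-1}}+\|DF(u)\|_{H^{-1}} .$$
\begin{itemize}
\item[$(i)$] If $\EE\,\Phi(z,\mathsf b)=0$ for all $z$, then
$\|X\|_q\lesssim K^{-1/2}$ for each $q<\infty$.
\item[$(ii)$] If $\Phi=P(z)\,\wick{T^\sigma_\Psi}$, with $P$ a fixed polynomial
of degree at most three and $\|\Psi^\flat\|_{L^2}\le C\ve$, then
$\|X\|_2\le C\ve K^{-1/2}$.
\end{itemize}
\end{lema}
\begin{proof}
We argue by induction on the degree in $z$. Both hypotheses are inherited by the
derivatives $\partial_z^i\Phi$. For $f$ supported in $I$ we have
$$\|f\|^2_{H^{-1}}\le C\sum_{n\in\mathbb Z}\langle n\rangle^{-2}
\Big|\int fe^{inx}\Big|^2,$$
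and $\|\psi e^{inx}\|_{C^{2/5}}\le C\langle n\rangle^{2/5}$. Hence the bound for
the second term of $X$ follows from the bound for $F$.

By Lemma~\ref{wick}, $|\nu_L(F)|\lesssim K^{-1/2}$ in case (i), and
$|\nu_L(F)|\lesssim K^{-1}$ in case (ii). In view of Lemma~\ref{conc}, it remains
to estimate $F(\phi+w)-F(\phi)$. The same computation, restricted to the terms
linear in $w$, bounds $DF$. Let $b_w(x)$ be the supremum of $|\beta_x^w(y)|$ over
the relevant range $|y|\lesssim1$. Then
\begin{equation}\label{bw}
\|b_w\|_{L^2}\lesssim K^{-1/2}\|w\|_{H^1},\qquad
\|b_w\|_{L^\infty}\lesssim\|w\|_{H^1}.
\end{equation}

The terms without a factor $\beta^w$ have the form
$\int\psi\,w^i\,\partial_z^i\Phi[\phi]$, with $i\ge1$. They are bounded by
$C\|w\|_{H^1}^i\|\psi\,\partial_z^i\Phi[\phi]\|_{H^{-1}}$, to which the induction
hypothesis applies. By \eqref{bw} and Lemma~\ref{moments}, the other terms are
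$\lesssim K^{-1/2}h^3$. This proves (i).

In case (ii), we may assume that $|\beta^\phi|\le K^{1/100}$ on $I$. The terms
with at least two factors $\beta^w$ are then $\lesssim K^{-9/10}h^3$. Consider
the term with a single factor $\beta^w$, say in the first variable. Since
$d\beta_x^w(y)=K^{-1/2}w'(x+y/K)\,dy$, it equals, up to conjugating $w$,
$$K^{-1/2}\int w'(x)\int\big(\psi P(\phi+w)\big)(x-s/K)\,Y_s(x)\,ds\,dx,$$
where
$$Y_s(x)=\int\Psi(s,s+y_2,s+y_3)\,
\wick{d(\beta_x^\phi)^{\sigma_2}(y_2)\,d(\beta_x^\phi)^{\sigma_3}(y_3)}.$$
Replacing $x-s/K$ by $x$ produces an error $\lesssim K^{-9/10}h^2$, by the
H\"older regularity of $\psi P(\phi+w)$. What remains involves $Y=\int Y_s\,ds$,
which is the double Wick integral with kernel $\Psi^\flat$. For the Brownian
motion, its fourth moment is at most $C\ve^4$. By Lemma~\ref{wick}, the fourth
moment under $\nu_L$ differs from this by a quantity $\lesssim K^{-1/2}$. Thus
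$\|Y(x)\|_4\le C\ve$, and the term is at most $C\ve K^{-1/2}h^2$ on a set $\G$.
This proves (ii).
\end{proof}

We now expand $B_2+B_3$. Since
$$\tfrac12\,\delta_y(\rho^2)(\rho_++\rho_-)
=\tfrac23\,\delta_y(\rho^3)-\tfrac16(\delta_y\rho)^3,$$
we have
\begin{equation}\label{B23}
B_2+B_3=\frac{2g}3\iint k\,\delta_y\chi\,\rho^3
+g\iint\chi k\Big(\frac16(\delta_y\rho)^3
+\frac12\,\delta_y(\rho^2)|\delta_yu|^2\Big).
\end{equation}
We call \emph{pressure term} an integral of a polynomial of degree at most six in
nearby values of $u$, against a coefficient that is $\lesssim1/\ell$ and
supported in $|x|\le2\ell$. The first integral in \eqref{B23} is of this kind.

Substituting $u(x+y/K)=u(x)+K^{-1/2}\beta_x^u(y)$, the second integral becomes
\begin{equation}\label{expansion}
\sum_{n=3}^6K^{1-n/2}\int\chi\,\Phi_n[u].
\end{equation}
Here $\Phi_n$ has degree $n$ in $\beta$ and $6-n$ in $z$, and it changes sign
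under the reflection $\beta(y)\to\beta(-y)$. The leading density is
\begin{equation}\label{Phi3}
\Phi_3=\Re\big(\bar z^3\,T^{+++}_{\Psi_1}+|z|^2\bar z\,T^{++-}_{\Psi_2}\big),
\end{equation}
where $\Psi_1$ and $\Psi_2$ are real multiples of the even Lipschitz function
$$\int|\kappa'(s)|\prod_i\mathbf 1_{|y_i|\le|s|/2}\,ds
=2\kappa\big(2\max_i|y_i|\big).$$
The normal form removes most of $\Phi_3$.

\begin{lema}\label{normal}
There is a functional $G=K^{-5/2}\int\chi\,\Gamma[u]$, with $\Gamma$ a density of
degree six and $\nu_L(G)=0$, that has the following property. Let
$\tilde B=B+\frac d{dt}G$ be the derivative of $A+G$ along \eqref{NLS}. Then
$\nu_L(\tilde B)\ge2c_0$, and $\tilde B-B_1$ is the sum of
\begin{itemize}
\item a pressure term;
\item a term $K^{-5/2}\int\chi\,\Phi'[u]$, with $\Phi'$ a density of degree at
most ten;
\item an expression \eqref{expansion} in which $\Phi_4$ is odd under reflection,
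and $\Phi_3$ has the form \eqref{Phi3} with real even kernels such that
$\|\Psi_j^\flat\|_{L^2}\le C\ve$.
\end{itemize}
\end{lema}
\begin{proof}
Let $v=\kappa_K*u=u+K^{-1/2}\int\kappa\,\beta^u$. For real even functions
$\Xi_1,\Xi_2\in C_0^\infty(\R^3)$, we set
$$G=K^{-5/2}\int\chi\,\Im\big(\bar v^3\,T^{+++}_{\Xi_1}(\beta^u_x)
+|v|^2\bar v\,T^{++-}_{\Xi_2}(\beta_x^u)\big)dx .$$
This functional is odd under conjugation, so its mean is zero. It depends on $u$
only through smooth averages, so it can be differentiated along continuous
solutions.

The nonlinearity contributes the term with $\Phi'$. The linear part of the
equation gives
$$\partial_tv=iK^{3/2}\int\kappa''\beta^u,\qquad
\partial_tT^\sigma_\Xi=iK^2\,T^\sigma_{\Omega_\sigma\Xi},\qquad
\Omega_\sigma=\sum_{i=1}^3\sigma_i\partial_i^2 .$$
Its contribution thus has the form \eqref{expansion}, with densities that are odd
under reflection. In \eqref{Phi3} it replaces $\Psi_j$ by
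$\Psi_j+\Omega_\sigma\Xi_j$, where $\sigma$ is the corresponding triple of signs.

We now choose $\Xi=\Xi_j$. We have
$(\Omega_\sigma\Xi)^\flat=p(D)\Xi^\flat$, where $p$ is a nonzero real quadratic
form on $\R^2$. Let $f=\Psi_j^\flat$, which is real, even, Lipschitz and
compactly supported. We define $\varphi$ by
$$\widehat\varphi(\xi)=-\widehat f(\xi)\,\zeta(\ve|\xi|)\,
\frac{1-\zeta(p(\xi)/\ve^6)}{p(\xi)} .$$
The Fourier transform of $f+p(D)\varphi$ is bounded by $|\widehat f|$. It is
supported in the union of $\{|\xi|\ge1/(2\ve)\}$ and a set of measure $O(\ve^2)$.
Hence $\|f+p(D)\varphi\|_{L^2}\le C\ve$. Each Schwartz seminorm of $\varphi$ is
$\lesssim1$, so this bound survives after we cut off $\varphi$ at a radius
$\lesssim1$. Then $\Xi(y)=\kappa(y_1)\varphi(y_2-y_1,y_3-y_1)$ is real and even,
and $\Xi^\flat=\varphi$, as required.

Finally, the mean of $G$ is constant along the first solution of
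Lemma~\ref{stat}. The contribution of the potential $m_L$ to its derivative is
$\lesssim\ell K^{-5/2}\lesssim K^{-1}$ in $L^1(\nu_L)$. Therefore
$|\nu_L(\tilde B-B)|\lesssim K^{-1}$, and we conclude by Lemma~\ref{force}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transport} when $W=0$]
We estimate the modulus of the functional $\tilde B$ of Lemma~\ref{normal}.

\emph{Step 1. The contraction of $\Phi_3$ is almost a derivative.} Since the
kernels are real and even,
$$\Phi_3=\wick{\Phi_3}+\Re\Big(|z|^2\bar z\int\beta\,d\mu\Big),$$
with $\mu$ a real odd measure. Let $\Pi(z)=|z|^4/4$. The contribution of the last
term to $\tilde B$ is an integral, over $s=y/K>0$ and against $\mu$, of
\begin{multline*}
\int\chi(x)\,\nabla\Pi(u(x))\cdot\big(u(x+s)-u(x-s)\big)dx\\
=\int\big(\chi(x)\nabla\Pi(a)+\chi(x+s)\nabla\Pi(b)\big)\cdot(b-a)\,dx,
\end{multline*}
where $a=u(x)$ and $b=u(x+s)$. The polynomial
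$(\nabla\Pi(a)+\nabla\Pi(b))\cdot(b-a)-2(\Pi(b)-\Pi(a))$ vanishes to third order
in $b-a$. Hence this contribution is the sum of pressure terms and of a term
$K^{-3/2}\int\chi\,\Phi''[u]$, with $\Phi''$ a density of degree four.

\emph{Step 2. Terms estimated in absolute value.} By Lemma~\ref{moments}, we may
assume that $|\phi|$ and $|\beta^\phi|$ are at most $K^{1/1000}$ for
$|x|\le3\ell$. Let $\E(w)\le h=\lambda K^{1/2}$. We use \eqref{bw},
\eqref{param} and $\|w\|_{L^\infty}^4\le C\E(w)$. Up to factors
$\lesssim(1+\lambda)^{1/2}$, they give
\begin{gather*}
\|w\|_{L^2}\le K^{1/4},\qquad \|w\|_{L^\infty}\le K^{1/8},\qquad
\|\chi\|_{L^2}\le K^{3/4},\\
\|b_w\|_{L^2}\le K^{-1/4},\qquad \|b_w\|_{L^\infty}\le K^{1/4}.
\end{gather*}
Consider a term of $\int\chi\,\Phi[\phi+w]$ with $i$ factors $w$ and $j$ factors
$\beta^w$. Placing two factors in $L^2$, we find that it is
$\lesssim(1+\lambda)^5K^{e(i,j)+1/100}$. Here $e(1,0)=1$, $e(0,1)=\frac12$ and,
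for $i+j\ge2$,
$$e(i,0)=\frac{i+2}8,\qquad e(i,1)=\frac{i-1}8,\qquad
e(i,j)=\frac{i+2j-8}8\quad(j\ge2).$$
We compare these exponents with the prefactors.
\begin{itemize}
\item For $\Phi'$ and for $G$, the prefactor is $K^{-5/2}$ and $e\le\frac32$.
\item For $\Phi_5$, $\Phi_6$, $\Phi''$ and the pressure terms, the prefactor is
$\lesssim K^{-3/2}$ and $e\le1$.
\item For $\Phi_4$, the prefactor is $K^{-1}$, and $e\le\frac12$ unless
$(i,j)=(1,0)$.
\item For $\wick{\Phi_3}$, the prefactor is $K^{-1/2}$, and $e\le\frac14$ when
$j\ge1$ and $i+j\ge2$.
\end{itemize}
All these terms are therefore $\lesssim K^{-1/5}(1+\lambda)^5$.

\emph{Step 3. Terms estimated by cancellation.} There remain the terms of
$\Phi_4$ and $\wick{\Phi_3}$ that are linear in $w$, and the terms of
$\wick{\Phi_3}$ with $j=0$ and $i=2,3$. We decompose $\chi$ into $O(\ell)$ pieces
by a partition of unity at scale one, and apply Lemma~\ref{cancel} to each piece.
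Note that $\EE\,\Phi_4(z,\mathsf b)=0$, because $\Phi_4$ is odd under reflection.

By the Cauchy-Schwarz inequality in the sum over the pieces, on a set $\G$ the
linear term of $\Phi_4$ is
$\lesssim K^{-3/2}\sqrt{\ell h}\lesssim K^{-1/2}(1+\lambda)$. In the same way,
the linear term of $\wick{\Phi_3}$ is at most $C\ve K^{-1}\sqrt{\ell h}$.

For the last terms, we use Lemma~\ref{cancel}-(i) with large $q$. It allows us to
assume that the $H^{-1}$ norm of each piece of
$\chi\,\partial_z^i\wick{\Phi_3}[\phi]$ is at most $K^{-1/2+1/100}$. The sum of
the local $H^1$ norms of $w^i$ is at most $Ch^{5/4}$. Hence these terms are
$\lesssim K^{-3/8+1/100}(1+\lambda)^2$.

\emph{Step 4. Conclusion.} Taking \eqref{B1} into account, $\tilde B$ has modulus
$$C\sqrt{Kh/\ell}+C\ve K^{-1}\sqrt{\ell h}
+C\ve^{-C}K^{-1/5}\big(1+hK^{-1/2}\big)^5 .$$
The functional $\tilde A=A+G$ has modulus $C(\sqrt{\ell h}+h)$ plus the last of
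these three terms. We choose
$$h=\tau^2K^{1/2}/\ve=\tau^2(t/\ve)^{1/2},$$
with $\tau$ small and fixed. By \eqref{param},
$$\sqrt{Kh/\ell}=\tau,\qquad \ve K^{-1}\sqrt{\ell h}=\tau,\qquad
\sqrt{\ell h}=\tau t .$$
Finally, we take $\ve=t^{-a}$, with $a>0$ so small that $K\ge\ve^{-C_0}$ for
large $t$ and that the third term tends to zero as $t\to\infty$. Then
Proposition~\ref{criterion} applies to $\tilde A$ and $\tilde B$. By
\eqref{conv}, the theorem holds with $\alpha=\frac{1+a}2>\frac12$. The almost
sure statement again follows from the Borel-Cantelli lemma.
\end{proof}

\end{document}
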